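\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\xib}{\underline{\xi}}
\newcommand{\qb}{\underline{q}}
\newcommand{\ep}{\varepsilon}

\title{Spherical black holes in a Friedmann universe\\ with a massless scalar field have finite final mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

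\begin{document}
\maketitle

\begin{abstract}
Zel'dovich and Novikov argued in 1967 that a black hole in an expanding universe could accrete fast enough to grow in proportion to the cosmological horizon. Since the work of Carr and Hawking, this has been expected not to happen to black holes formed by local processes, on the evidence of self-similar solutions and numerical simulations. We settle the question for the spherically symmetric Einstein--scalar field system, which includes the stiff fluid, with no assumption of smallness or self-similarity. Every black hole inside an asymptotically Friedmann outgoing cone has finite final mass. The solution converges to the Friedmann solution in the far region and to Schwarzschild near the horizon, and the mass obeys the accretion law $dm/dt\sim \frac43 m^2t^{-2}$. The proof rests on a new quasi-local mass, which vanishes on the Friedmann solution and grows at most like the scale factor.
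\end{abstract}

\section{Introduction}

In a spatially flat Friedmann universe the density decays like $t^{-2}$. If the expansion is otherwise neglected, the mass of a black hole should therefore obey
\begin{equation}\label{ZN}
\frac{dm}{dt}=K\frac{m^2}{t^2}
\end{equation}
for a constant $K>0$. Zel'dovich and Novikov \cite{ZN} observed that \eqref{ZN} has bounded solutions, but also the solution $m=t/K$. A black hole formed with a size comparable to the cosmological horizon, as primordial black holes are, might thus grow as fast as the universe. The derivation of \eqref{ZN} is not valid in that regime, and Carr and Hawking \cite{CH} argued that a black hole formed by local processes in fact grows very little. We refer to the review \cite{CHM} for the history of the problem.

We study this question for spherically symmetric solutions of the Einstein--scalar field system
\begin{equation}\label{ESF}
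\mathrm{Ric}(g)=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0,\qquad g=-\Omega^2(u,v)\,du\,dv+r^2(u,v)\,d\sigma_{\mathbb S^2}.
\end{equation}
Where $\nabla\phi$ is timelike, \eqref{ESF} describes a stiff fluid, whose pressure equals its density. The Hawking mass $m$ is defined by $1-\frac{2m}{r}=g(\nabla r,\nabla r)$. The flat Friedmann solution of \eqref{ESF} is
\begin{equation}\label{FLRW}
g_*=\eta\,(-d\eta^2+d\rho^2+\rho^2d\sigma_{\mathbb S^2}),\qquad \phi_*=\frac{3k}{2}\log\eta,\qquad k:=\frac1{\sqrt3}.
\end{equation}
Its cosmic time is $\frac23\eta^{3/2}$. We give it the advanced time $v=(\frac{\eta+\rho}{2})^{3/2}$, so that $r=v$ and $\phi_*=k\log v$ on the cone $\{\rho=\eta\}$. The ingoing cone labelled by $v$ reaches the centre at the cosmic time
\begin{equation}\label{t.def}
t=\frac{4\sqrt2}{3}\,v.
\end{equation}
A star will always denote a quantity computed for \eqref{FLRW} and regarded as a function of $(v,r)$.

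We pose smooth data for \eqref{ESF}, with $r>0$, on an outgoing cone $C_0=\{u_0\}\times[v_0,+\infty)$ and an ingoing cone $\underline C_0=[u_0,u_1]\times\{v_0\}$. We make two assumptions. The first is that $C_0$ is asymptotically Friedmann: for some $\delta>\frac13$,
\begin{equation}\label{H1}
r(u_0,v)=v,\qquad |v\rd_v\phi-k|(u_0,v)+|(v\rd_v)^2\phi|(u_0,v)\ls v^{-\delta}.
\end{equation}
The second is that a black hole is present, in the sense that
\begin{equation}\label{H2}
\rd_vr(u_1,v_0)\le0.
\end{equation}
Each ingoing cone of the maximal development then contains exactly one sphere on which $\rd_vr=0$ (Lemma~\ref{exterior.lemma}). These spheres form the apparent horizon. We denote their radius by $r_A(v)$ and their mass by $m_A=\frac12r_A$. For large $v$, the functions $(v,r)$ are coordinates on the region $\{r_A(v)\le r\le v\}$ between the apparent horizon and $C_0$.

\begin{thm}\label{main.thm}
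Let $(g,\phi)$ be the maximal future development of smooth spherically symmetric data satisfying \eqref{H1} and \eqref{H2}.
\begin{enumerate}[I.]
\item\label{part1} \emph{(Finite final mass.)} The limit $m_f=\lim_{v\to+\infty}m_A(v)$ exists, and $0<m_f<+\infty$. There is an event horizon $\{u=u_H\}$, with $u_0<u_H\le u_1$: the development contains $[u_0,u_H]\times[v_0,+\infty)$, and as $v\to+\infty$
\[
r(u_H,v)\to2m_f,\qquad \frac{r(u,v)}{v}\to1\quad\text{for every }u<u_H.
\]
\item\label{part2} \emph{(Convergence to the Friedmann solution.)} There are constants $\Lambda>0$ and $\phi_\infty\in\mathbb R$ such that, for large $v$ and $\Lambda v^{1/3}\le r\le v$,
\begin{equation}\label{far.est}
\frac{|m-m_*|}{r}+|\rd_vr-(\rd_vr)_*|+|\phi-\phi_*-\phi_\infty|+r|\rd_v\phi-(\rd_v\phi)_*|\ls\Big(\frac{v^{1/3}}{r}\Big)^{1/2}.
\end{equation}
\item\label{part3} \emph{(Convergence to Schwarzschild and accretion law.)} Define $t$ by \eqref{t.def}. In the coordinates $(t,r)$, the following limits hold as $t\to+\infty$, uniformly on $\{r_A\le r\le R\}$ for every $R$:
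\begin{equation}\label{near.est}
g\to-\Big(1-\frac{2m_f}{r}\Big)dt^2+2\,dt\,dr+r^2d\sigma_{\mathbb S^2},\qquad t\,\rd_t\phi\to k,\qquad t\,\rd_r\phi\to-k\Big(1+\frac{2m_f}{r}\Big).
\end{equation}
Moreover,
\begin{equation}\label{accretion}
\frac{dm_A}{dt}=\Big(\frac43+o(1)\Big)\frac{m_f^2}{t^2}.
\end{equation}
\end{enumerate}
\end{thm}

Thus \eqref{ZN} always becomes correct at late times, with $K=\frac43$, and only its bounded solutions are realised. The data may be arbitrarily large. They may contain anti-trapped spheres, and $\nabla\phi$ need not be timelike.

\subsection{Mass monotonicity and the scale-critical obstruction}

In the asymptotically flat setting, the finiteness of the final mass is elementary. Outside the apparent horizon, $m$ decreases along future-directed ingoing rays, so that
\begin{equation}\label{naive}
m_A(v)\le m(u_0,v),
\end{equation}
and the right-hand side is bounded by the Bondi mass. This bound is the starting point of the large-data theory of Christodoulou \cite{Chr87}, Dafermos \cite{Daf} and Dafermos--Rodnianski \cite{DR05}.

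Under \eqref{H1} we have instead $m(u_0,v)\sim v/8$. The Bondi mass is infinite, and \eqref{naive} allows precisely the linear growth that we wish to exclude. Relatedly, the potential $2m/r^3$ in the wave equation for $r\phi$ has the scale-critical size $r^{-2}$ near $C_0$, with a coefficient that is not small. A priori, the solution could stay far from the Friedmann solution in the whole region $r\sim v$ for all time.

\subsection{Our strategy: a mass relative to the Friedmann solution}

We first explain where the main quantity comes from; this paragraph is not used in the proofs. Suppose that a spacelike hypersurface with unit normal $\mathbf n$ has mean curvature $\sqrt3\,\mathbf n\phi$, as the flat slices of \eqref{FLRW} do. In the Hamiltonian constraint, the mean curvature then cancels the kinetic energy of $\phi$, and the scalar curvature is non-negative. Hence Geroch's monotonicity \cite{Ger} applies to the Riemannian Hawking mass of the spheres. Twice this mass equals
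\[
\mm=2m-r\,(\mathbf nr)^2,
\]
which vanishes identically on the Friedmann solution.

We do not construct such hypersurfaces. Instead, we transport $\mathbf n$ along outgoing and ingoing null rays by two ordinary differential equations, \eqref{out} and \eqref{in} below. The two transports do not commute, but \emph{the obstruction is a perfect square} (Lemma~\ref{square.lemma}). The resulting comparison principle replaces \eqref{naive}. On $C_0$, we find schematically
\begin{equation}\label{gronwall.intro}
v\frac{d\mm}{dv}=\frac13\,\mm+\text{incoming radiation}.
\end{equation}
We keep the scale-critical term $\frac13\mm$ and obtain $\mm\ls v^{1/3}$ from Gr\"onwall's inequality. This gives $m_A\ls v^{1/3}$ and part~\ref{part2}. The technique of allowing a scale-critical term to make a flux grow polynomially, and recovering the loss afterwards, is used by Van de Moortel \cite{VdM} for linear waves with small coefficients. Here there is no small parameter, and the exponent $\frac13$ comes from the exact identities.

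To remove the growth, we show that the flux through the apparent horizon controls $\rd_v\phi$ at small radii (Lemma~\ref{morawetz.lemma}). We propagate this control outwards with $r$-weights (Proposition~\ref{propagation.prop}), and use it to bound the mass entering the region $r\le v^{12/25}$. One pass through this argument lowers the exponent from $\frac13$ to $\frac{19}{100}$, and a second pass gives boundedness. Part~\ref{part3} then follows from a compactness argument and a Liouville theorem on Schwarzschild.

\subsection{Examples of data satisfying the assumptions}

On any outgoing cone $\{\eta-\rho=\mathrm{const}\}$ of \eqref{FLRW}, one has $r\frac{d\phi}{dr}=\frac{\sqrt3\rho}{2\eta+\rho}$ and $r\sim\eta^{3/2}$. Such a cone satisfies \eqref{H1} with $\delta=\frac23$. Theorem~\ref{main.thm} therefore covers black holes in spacetimes that are exactly Friedmann outside some outgoing cone, which is the usual meaning of formation by local processes.

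For a concrete family, let $C_0$ issue from a Friedmann sphere inside the Hubble radius, that is, with $0<2m<r$. On $\underline C_0$, let $\phi$ agree with $\phi_*$ near that sphere and be constant beyond a thin layer. Beyond the layer $m$ is a positive constant, so \eqref{H2} holds once $r$ has decreased to $2m$. The initial radius of these black holes can be arbitrarily close to the Hubble radius.

\subsection{Previous works on cosmological black holes and scope of the result}

Carr and Hawking \cite{CH} showed that no \emph{self-similar} solution attaches a black hole to an exact radiation-filled Friedmann universe. The stiff case was controversial. Lin, Carr and Fall \cite{LCF} proposed a self-similar growing black hole. Bicknell and Henriksen \cite{BH} showed that this construction is invalid, but obtained one by letting the fluid turn into null dust. The closest result to ours is that of Harada, Maeda and Carr \cite{HMC}, who excluded self-similar black holes for \eqref{ESF} in an exact or asymptotically Friedmann background. Results of this type leave open discretely self-similar growth, growth along a sequence of times, and unbounded sublinear growth. Without self-similarity, the evidence has been numerical, notably that of Harada and Carr \cite{HC}. We know of no earlier proof that the mass stays bounded, even for small black holes.

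The limiting profile of $\phi$ in \eqref{near.est} is the stationary test-field solution on Schwarzschild found in \cite{PST,Jac}, and \eqref{accretion} agrees with the rate that it predicts. Theorem~\ref{main.thm} shows that this profile is attained in the nonlinear evolution of all our data.

In the absence of black holes, Taylor \cite{Tay} proved the stability of decelerating Friedmann solutions of the spherically symmetric Einstein--massless Vlasov system. See also \cite{Ber} for scalar fields with a potential and \cite{Hag} for linear waves. Global solutions of \eqref{ESF} with infinite mass were constructed by Luk, Oh and Yang \cite{LOY}.

Our proof uses the algebraic structure of \eqref{ESF} and the value $k=1/\sqrt3$. It does not cover fluids with a smaller sound speed, such as radiation, and it does not address which data form a trapped sphere.

\section{Preliminaries}

We assume, without loss of generality, that $\frac13<\delta<\frac23$. Implicit constants may depend on the solution. All estimates are stated for $v$ sufficiently large.

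\subsection{The equations and the exterior region}

Set
\[
\lambda=\rd_vr,\qquad\nu=\rd_ur,\qquad M=2m,\qquad\mu=\frac Mr,\qquad\theta=r\rd_v\phi,\qquad\Theta=\frac\theta\lambda\quad(\text{where }\lambda>0).
\]
Then $1-\mu=-4\Omega^{-2}\lambda\nu$, and \eqref{ESF} gives the standard equations (see \cite{Chr93,DR05})
\begin{equation}\label{null.eq}
\begin{gathered}
\rd_u(r\lambda)=\rd_v(r\nu)=-\tfrac14\Omega^2,\qquad r\rd_u\rd_v\phi+\lambda\rd_u\phi+\nu\rd_v\phi=0,\\
\rd_v(\Omega^{-2}\lambda)=-r\Omega^{-2}(\rd_v\phi)^2,\qquad\rd_u(\Omega^{-2}\nu)=-r\Omega^{-2}(\rd_u\phi)^2.
\end{gathered}
\end{equation}
The maximal development is a relatively open past subset $\QQ$ of $[u_0,u_1]\times[v_0,+\infty)$ containing the initial cones. Apart from local existence, the only result that we quote is the generalized extension principle of \cite{Kom} (see also \cite{Daf}):

\smallskip\noindent\emph{If $([u_0,u]\times[v_0,v])\setminus\{(u,v)\}$ is contained in $\QQ$, has finite spacetime volume, and $r$ is bounded above and away from zero on it, then $(u,v)\in\QQ$.}\smallskip

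We define the exterior region $\RR=\QQ\cap\{\lambda\ge0\}$.

\begin{lemma}\label{exterior.lemma}
There is a smooth non-increasing function $u_A$ on $[v_0,+\infty)$ such that $\RR=\{u_0\le u\le u_A(v)\}$, and $\lambda$ vanishes exactly on $\{u=u_A(v)\}$. Moreover,
\begin{equation}\label{mu.C0}
\mu(u_0,v)=\tfrac14+O(v^{-\delta}),
\end{equation}
and $\nu<0$ in $\RR$ for large $v$.
\end{lemma}

\begin{proof}
By \eqref{null.eq}, $r\lambda$ is strictly decreasing in $u$ and $\Omega^{-2}\lambda$ is non-increasing in $v$. Hence $\RR$ and $\{\lambda>0\}$ are past sets. In $\RR$ we have $0\le r\lambda\le v$, so that
\[
r^2(u,v_0)\le r^2(u,v)\le r^2(u,v_0)+v^2,\qquad\int_{u_0}^u\Omega^2(u',v)\,du'\le4v.
\]
Suppose that a point of $\overline\RR$ lies outside $\QQ$. Among the points of its closed past rectangle that lie outside $\QQ$, choose one minimising $u+v$. The extension principle applies at that point and gives a contradiction. So $\RR$ is closed, and it has the stated form with $u_A$ non-increasing.

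If $\lambda(u_A(v),v)>0$, then $u_A(v)<u_1$ by \eqref{H2}, and the openness of $\QQ$ contradicts the definition of $u_A(v)$. Thus $\lambda(u_A(v),v)=0$. Uniqueness of the zero and smoothness of $u_A$ follow from $\rd_u(r\lambda)<0$.

On $C_0$, \eqref{null.eq} gives $v\frac{d}{dv}(1-\mu)=1-(1+\Theta^2)(1-\mu)$, with $\Theta^2=\frac13+O(v^{-\delta})$. This implies \eqref{mu.C0}. In particular $\nu(u_0,v)<0$ for large $v$, and this sign propagates inwards by the last equation in \eqref{null.eq}.
\end{proof}

We increase $v_0$ so that $\nu<0$ throughout $\RR$, and regard functions on $\RR=\{r_A(v)\le r\le v\}$ as functions of $(v,r)$. The symbol $\rd_v$ continues to denote the derivative \emph{along outgoing rays}. The coordinate vector fields of $(v,r)$ are
\[
T=\rd_v-\lambda\rd_r,\qquad\rd_r=\nu^{-1}\rd_u.
\]
With $\gamma=-\Omega^2/(4\nu)>0$ and $Z=r\rd_r\phi$, we have $\lambda=\gamma(1-\mu)$ and
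\begin{equation}\label{metric}
g=-4\gamma^2(1-\mu)\,dv^2+4\gamma\,dv\,dr+r^2d\sigma_{\mathbb S^2}.
\end{equation}
The equations \eqref{null.eq} become
\begin{gather}
r\rd_r\gamma=\gamma Z^2,\qquad r\rd_r\lambda=\gamma\mu,\qquad\rd_rM=(1-\mu)Z^2,\qquad r\rd_r\theta=-\lambda Z,\label{r.eq}\\
\rd_vM=\frac{\theta^2}{\gamma},\qquad r\rd_vZ=-\gamma\mu Z-\theta,\qquad r\rd_v\nu=\gamma\mu\nu.\label{v.eq}
\end{gather}
On the apparent horizon, $r=M$ and $\lambda=\rd_rM=0$. Therefore
\begin{equation}\label{rA.eq}
\frac{dr_A}{dv}=\frac{\theta^2}{\gamma}(v,r_A(v)).
\end{equation}
It follows that $r\ge M\ge r_A(v_0)>0$ in $\RR$. Since $\lambda$ and $\gamma$ are non-decreasing in $r$, we also have $\lambda\le1$ and $\gamma\ls1$.

Where $\lambda>0$, we use Christodoulou's variable $h$ \cite{Chr86} and its derivative, as in \cite{Chr93,LO}:
\[
h=\lambda^{-1}\rd_v(r\phi)=\phi+\Theta,\qquad W=\lambda\,\rd_vh.
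\]
They satisfy
\begin{equation}\label{h.eq}
r\rd_rh=-\frac{\mu\Theta}{1-\mu},\qquad\rd_v(r\Theta)=\frac{rW}{\lambda},\qquad\rd_rW=\frac{\gamma\theta}{r^2}(3\mu-\Theta^2).
\end{equation}
The first two identities follow from \eqref{r.eq} and the definitions. For the third, apply $\rd_v$ to $\rd_uh=-\frac{\mu}{1-\mu}\frac{\nu}{r}\Theta$ and use \eqref{v.eq}.

\subsection{The Friedmann solution}

Let $x=r/v$ and $y=\rho/\eta$. For \eqref{FLRW}, they are related by the increasing diffeomorphism $x=y\,(\frac{2}{1+y})^{3/2}$ of $[0,1]$; in particular $y\le x$. A direct computation gives
\begin{equation}\label{star}
\mu_*=\frac{y^2}{4},\qquad\Theta_*=\frac{\sqrt3\,y}{2+y},\qquad Z_*=-\frac{\sqrt3\,y}{2-y},\qquad\lambda_*=\frac{\sqrt2\,(2+y)}{3\sqrt{1+y}}.
\end{equation}
Writing $n_*=y/2$, we have
\begin{equation}\label{star2}
r\rd_rn_*=n_*+\frac{3n_*^2}{1-n_*},\qquad\lambda_*-x=\frac{\sqrt2\,(1-y)(2-y)}{3(1+y)^{3/2}}.
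\end{equation}
We denote by $\lambda_0=\frac{2\sqrt2}{3}$ the value of $\lambda_*$ at $x=0$, so that $t=2\lambda_0v$. By \eqref{h.eq}, $vW_*=\lambda_*\big[\Theta_*+\frac{\lambda_*-x}{x}\frac{d}{dx}(x\Theta_*)\big]$. This is a smooth function of $x\in[0,1]$, with
\begin{equation}\label{star3}
vW_*|_{x=1}=k,\qquad vW_*|_{x=0}=k\lambda_0.
\end{equation}

\section{Boundedness of the mass and convergence to the Friedmann solution}

\subsection{The relative mass and its transport equations}

A positive function $B$ determines a null frame $\ell=(\gamma B)^{-1}\rd_v$, $\underline\ell=-B\rd_r$, with $g(\ell,\underline\ell)=-2$, and a unit timelike vector $\mathbf n=\frac12(\ell+\underline\ell)$. We associate to $B$ the quantities
\begin{equation}\label{defs}
\begin{gathered}
A=\ell r=\frac{1-\mu}{B},\qquad n=\frac{A-B}{2},\qquad e=\frac{A+B}{2},\qquad w=1-e^2=\mu-n^2,\qquad\mm=rw,\\
q=r\ell\phi=\frac{\theta}{\gamma B},\qquad\qb=r\underline\ell\phi=-BZ,\qquad\xi=q-\sqrt3\,n,\qquad\xib=\qb-\sqrt3\,n.
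\end{gathered}
\end{equation}
We call $\mm=M-rn^2$ the \emph{relative mass}. Note that $e>0$ in $\RR$, and that $q=A\Theta$ where $\lambda>0$. On the Friedmann solution, the choice $B=1-n_*$ gives $n=n_*$ and $\mm=\xi=\xib=0$.

The two transport equations are
\begin{align}
\frac r\gamma\,\rd_v\log B&=1-B^2-\sqrt3\,\frac\theta\gamma,\label{out}\\
r\rd_r\log B&=\sqrt3\,Z-Z^2-1+\frac{1-\mu}{B^2}.\label{in}
\end{align}
They are linear in $B^{-2}$ and $B^2$ respectively:
\begin{equation}\label{linear}
r\rd_v(B^{-2})=2(\sqrt3\,\theta-\gamma)B^{-2}+2\gamma,\qquad r\rd_r(B^2)=2(\sqrt3\,Z-Z^2-1)B^2+2(1-\mu).
\end{equation}
Both source terms are non-negative in $\RR$. Positive initial values therefore give global positive solutions, towards the future for \eqref{out} and towards increasing $r$ for \eqref{in}.

\begin{lemma}\label{transport.lemma}
If $B$ satisfies \eqref{out}, then
\begin{equation}\label{m.out}
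\ell\,\mm=\frac nr\,\mm+e\,\xi^2.
\end{equation}
If $B$ satisfies \eqref{in}, then
\begin{align}
B\rd_r\mm&=-\frac nr\,\mm+e\,\xib^2,\label{m.in}\\
Br\rd_rn&=n(B+3n)+\sqrt3\,A\xib+\tfrac12(w+\xib^2),\label{n.in}\\
Br\rd_r\xi&=(n+\sqrt3\,\xib)\,\xi+(3n-2A)\,\xib-\tfrac{\sqrt3}{2}(w+\xib^2).\label{xi.in}
\end{align}
\end{lemma}

\begin{proof}
From \eqref{out} and \eqref{v.eq},
\[
r\ell B=1-B^2-\sqrt3\,Bq,\qquad r\ell A=AB-A^2+\sqrt3\,Aq-q^2.
\]
Since $A^2+B^2-AB=e^2+3n^2$, the sum of these is $2r\ell e=w-\xi^2$. Then $\ell\mm=Aw-e(w-\xi^2)$, which is \eqref{m.out}.

From \eqref{in} and \eqref{r.eq},
\[
Br\rd_rB=AB-B^2-\sqrt3\,B\qb-\qb^2,\qquad Br\rd_rA=1-A^2+\sqrt3\,A\qb,\qquad Br\rd_rq=A\qb+(\sqrt3\,\qb-2n)q.
\]
The sum of the first two is $2Br\rd_re=w-\xib^2$, which gives \eqref{m.in}. Their difference gives \eqref{n.in}. Subtracting $\sqrt3$ times \eqref{n.in} from the third gives \eqref{xi.in}.
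\end{proof}

The next identity is the main point of the paper. It shows that \eqref{out} preserves supersolutions of \eqref{in}.

\begin{lemma}\label{square.lemma}
Let $B$ satisfy \eqref{out} in $\RR$. Denote by $P$ the left-hand side of \eqref{in} and by $Q$ its right-hand side. Then
\begin{equation}\label{square}
\frac r\gamma\,\rd_v(P-Q)=(1-2\mu-2B^2)(P-Q)+(\xi+\xib)^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\LL=\frac r\gamma\rd_v$, $\DD=r\rd_r=\frac r\nu\rd_u$ and $\vartheta=\theta/\gamma$. By \eqref{r.eq} and \eqref{v.eq},
\begin{gather*}
\LL\DD=\DD\LL+(1-2\mu)\DD+(Z^2-1)\LL,\\
\LL Z=-\mu Z-\vartheta,\qquad\LL\mu=\vartheta^2-\mu(1-\mu),\qquad\DD\vartheta=-(1-\mu)Z-Z^2\vartheta.
\end{gather*}
We apply the commutation formula to $\log B$, and differentiate $Q$ directly. Using \eqref{out}, this gives
\begin{align*}
\LL P&=(1-2\mu-2B^2)P+(Z^2-1)(1-B^2)+\sqrt3(1-\mu)Z+\sqrt3\,\vartheta,\\
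\LL Q&=(2Z-\sqrt3)(\mu Z+\vartheta)-\frac{\vartheta^2}{B^2}+\frac{1-\mu}{B^2}\big(\mu-2+2B^2+2\sqrt3\,\vartheta\big).
\end{align*}
Substituting $1-\mu=AB$ and collecting powers of $Z$ and $\vartheta$, we find
\[
\LL(P-Q)-(1-2\mu-2B^2)(P-Q)=\Big(\frac\vartheta B-BZ\Big)^2-2\sqrt3\,(A-B)\Big(\frac\vartheta B-BZ\Big)+3(A-B)^2.
\]
The right-hand side equals $(q+\qb-2\sqrt3\,n)^2$.
\end{proof}

\subsection{Growth of the relative mass}

We now combine the two transports. This produces, on each ingoing cone, a frame whose relative mass is positive down to the apparent horizon and much smaller than $M$ at $C_0$.

\begin{prop}\label{frame.prop}
For every large $v$, there is a positive solution of \eqref{in} on $[r_A(v),v]$ for which $\mm>0$ on the whole interval, and
\begin{equation}\label{frame.est}
\mm\ls v^{1/3},\qquad|n-\tfrac12|+|\xi|\ls v^{-1/3}\qquad\text{at }r=v.
\end{equation}
\end{prop}

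\begin{proof}
On $\{v=v_0\}$, solve \eqref{in} outwards with $B=1$ at $r_A(v_0)$. There $e=\frac12$, so $\mm>0$ on this cone by \eqref{m.in}. Every point of $\RR$ is joined to $\{v=v_0\}$ by an outgoing ray in $\RR$, so we may extend $B$ to $\RR$ by \eqref{out}. By \eqref{m.out} and Lemma~\ref{square.lemma},
\begin{equation}\label{signs}
\mm>0\quad\text{and}\quad P\ge Q\qquad\text{in }\RR.
\end{equation}

On $C_0$ we have $\gamma=\frac43+O(v^{-\delta})$ and $\sqrt3\,\theta=1+O(v^{-\delta})$. The first equation in \eqref{linear} becomes
\[
v\frac{d}{dv}B^{-2}=\Big(-\frac23+O(v^{-\delta})\Big)B^{-2}+\frac83+O(v^{-\delta}).
\]
Since $\delta<\frac23$, we get $B^{-2}=4+O(v^{-\delta})$. Up to errors $O(v^{-\delta})$, it follows that $B=\frac12$, $A=\frac32$, $n=\frac12$ and $\xi=0$ on $C_0$. As $\ell=A\frac{d}{dv}$ there, \eqref{m.out} reads
\[
v\frac{d\mm}{dv}=\Big(\frac13+O(v^{-\delta})\Big)\mm+O(v^{1-2\delta}).
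\]
Since $1-2\delta<\frac13$, Gr\"onwall's inequality gives $\mm\ls v^{1/3}$ on $C_0$.

Now fix $v$, and let $\hat B$ be the solution of \eqref{in} that agrees with $B$ at $r_A(v)$. We mark its associated quantities with a hat. By \eqref{signs} and \eqref{m.in}, $\hat\mm>0$ on $[r_A(v),v]$. Also by \eqref{signs}, $B^2$ is a supersolution of the second equation in \eqref{linear}, so $\hat B\le B$.

For fixed $\mu\le1$, $n$ is a decreasing function of $B$. At $r=v$ we therefore have $\hat n\ge n>0$, and
\[
\hat\mm=M-r\hat n^2\le M-rn^2=\mm\ls v^{1/3}.
\]
At the same point, $\hat n^2=\mu-\hat w=\frac14+O(v^{-\delta})$ and $\hat e=1+O(v^{-2/3})$. Hence $\hat n-\frac12$ and $\hat\xi=(\hat e+\hat n)\Theta-\sqrt3\,\hat n$ are $O(v^{-\delta})$, and $\hat B$ has the required properties.
\end{proof}

\subsection{Estimates in the far region}

From now on we write
\[
\ep=\ep(v,r)=\Big(\frac{v^{1/3}}{r}\Big)^{1/2}.
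\]
By \eqref{H1}, there is a constant $\phi_\infty$ such that $\phi=k\log v+\phi_\infty+O(v^{-\delta})$ on $C_0$.

\begin{prop}\label{far.prop}
There exists $\Lambda>0$ such that $r_A(v)<\Lambda v^{1/3}$ for large $v$. For $\Lambda v^{1/3}\le r\le v$, we have $\mu\le\frac13$, $\lambda\sim1$ and
\begin{equation}\label{far}
|\sqrt\mu-\sqrt{\mu_*}|+|\Theta-\Theta_*|+|\lambda-\lambda_*|+|\phi-\phi_*-\phi_\infty|\ls\ep.
\end{equation}
\end{prop}

\begin{proof}
Fix $v$ and use the frame of Proposition~\ref{frame.prop}. We make the bootstrap assumption
\begin{equation}\label{boot}
|n-n_*|+w\le\ep^{1/2}
\end{equation}
on an interval $[r_1,v]$, where $r_1\ge\max\{r_A(v),\Lambda v^{1/3}\}$. It holds strictly at $r=v$ by \eqref{frame.est}. The constants below do not depend on $\Lambda$, provided that $\Lambda$ is large.

Since $w>0$ and $\ep\le\Lambda^{-1/2}$, \eqref{boot} implies
\[
\tfrac14\le A,B,e\le2,\qquad\mu=n^2+w\le\tfrac13,\qquad\int_{r_1}^v|n|\,\frac{dr}{r}\le1.
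\]
We integrate \eqref{m.in} inwards. Using $\mm>0$ and \eqref{frame.est}, we obtain
\[
\mm(r)+\int_r^v\xib^2\,dr'\ls v^{1/3}.
\]
Set $F=|\xib|+\xib^2+w$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{F.est}
w\ls\ep^2,\qquad\int_r^vF\,\frac{dr'}{r'}\ls\ep.
\end{equation}

Since $B=1-n+O(w)$, equation \eqref{n.in} reads $r\rd_rn=n+\frac{3n^2}{1-n}+O(F)$. Comparing with \eqref{star2}, we see that $D=(n-n_*)/r$ satisfies
\[
|\rd_rD|\ls\frac{|n|+n_*}{r}\,|D|+\frac{F}{r^2},\qquad|D|\ls v^{-4/3}\quad\text{at }r=v.
\]
Gr\"onwall's inequality and \eqref{F.est} give $|D|\ls\ep/r$. Thus $|n-n_*|+w\ls\ep$, which improves \eqref{boot} when $\Lambda$ is large. By continuity, all these estimates hold down to $r_1=\max\{r_A(v),\Lambda v^{1/3}\}$. As $\mu=1$ at $r_A(v)$, we conclude that $r_A(v)<\Lambda v^{1/3}$.

The estimate for $\sqrt\mu$ follows from $\mu=n^2+w$. By \eqref{xi.in}, $r|\rd_r\xi|\ls(|n|+F)|\xi|+F$, so $|\xi|\ls\ep$. This gives the estimate for $\Theta=(\xi+\sqrt3\,n)/A$. Finally,
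\[
r\rd_r\log\lambda=\frac{\mu}{1-\mu}=r\rd_r\log\lambda_*+O(\ep),\qquad r\rd_r\phi=-\frac{\xib+\sqrt3\,n}{B}=Z_*+O(\ep+F).
\]
Integrating these from $r=v$ gives the statements on $\lambda$ and $\phi$.
\end{proof}

Proposition~\ref{far.prop} proves part~\ref{part2} of Theorem~\ref{main.thm}. We next record what it gives at the radius $v^{2/3}$, where the analysis of the inner region begins.

\begin{cor}\label{far.cor}
We have $M\ls v^{1/3}$ for $r\le v^{2/3}$, and $\Theta^2\ls v^{1/3}/r$ for $\Lambda v^{1/3}\le r\le v^{2/3}$. Moreover,
\begin{equation}\label{W.far}
|W|\ls v^{-1}\quad\text{for }v^{2/3}\le r\le v,\qquad vW(v,v^{2/3})\to k\lambda_0.
\end{equation}
The function $h_1(v)=h(v,v^{2/3})$ satisfies $|h_1'(v)|\ls v^{-1}$.
\end{cor}

\begin{proof}
By \eqref{far}, $\sqrt\mu+|\Theta|\ls x+\ep$, and $x\le\ep$ when $r\le v^{2/3}$. Together with the monotonicity of $M$ in $r$, this gives the first two bounds.

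On $C_0$, \eqref{H1} and \eqref{star3} give $W-W_*=O(v^{-1-\delta})$. By \eqref{h.eq} and \eqref{far},
\[
|\rd_r(W-W_*)|\ls\frac{\ep(x+\ep)^2}{r^2}\ls\frac{\ep}{v^2}+\frac{\ep^3}{r^2}.
\]
Hence $|W-W_*|\ls v^{-4/3}+v^{1/2}r^{-5/2}\ls v^{-7/6}$ for $r\ge v^{2/3}$, and \eqref{W.far} follows from \eqref{star3}. Lastly, $h_1'=\lambda^{-1}W-(\lambda-\frac23v^{-1/3})\rd_rh$, and $|\rd_rh|\ls\ep^3/r=v^{-7/6}$ at $r=v^{2/3}$.
\end{proof}

\subsection{An integrated estimate from the horizon flux}

The next estimate requires no upper bound on the mass. It comes from a radial multiplier with weight $r^{-p}$, of a kind that is standard for spherically symmetric waves on Schwarzschild (see \cite{DR09}). In our setting the nonlinear term has a good sign, and the horizon term is an exact derivative.

\begin{lemma}\label{morawetz.lemma}
For every $p>2$,
\[
\int_{v_0}^{+\infty}\ \sup_{r_A(v)\le r\le v}\big(r^{-p}\theta^2\big)\,dv<+\infty.
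\]
\end{lemma}

\begin{proof}
We have $TM=(\theta^2-\lambda^2Z^2)/\gamma$. Differentiating in $r$ and using \eqref{r.eq} gives
\begin{equation}\label{morawetz}
T\Big(\frac{\rd_rM}{r^p}\Big)+\rd_r\Big(\frac{\theta^2+\lambda^2Z^2}{\gamma r^p}\Big)=-\frac{(p-2)(\theta^2+\lambda^2Z^2)+2(\theta+\lambda Z)^2+2\theta^2Z^2}{\gamma r^{p+1}}.
\end{equation}
Let $I(v)=\int_{r_A(v)}^vr^{-p}\rd_rM\,dr\ge0$. We integrate \eqref{morawetz} in $r$. At $r=v$ we use $\lambda=1$, and at $r=r_A$ we use $\lambda=\rd_rM=0$ and \eqref{rA.eq}. The result is
\[
\frac{dI}{dv}+\frac{\theta^2}{\gamma r^p}\Big|_{r=v}+(p-2)\int_{r_A}^v\frac{\theta^2+\lambda^2Z^2}{\gamma r^{p+1}}\,dr\le r_A^{-p}\,\frac{dr_A}{dv}.
\]
The right-hand side has integral at most $r_A(v_0)^{1-p}/(p-1)$. The lemma follows because $\gamma\ls1$ and $|\rd_r(r^{-p}\theta^2)|\ls r^{-p-1}(\theta^2+\lambda^2Z^2)$.
\end{proof}

\subsection{Weighted estimates for the radiation field}

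Lemma~\ref{morawetz.lemma} deteriorates quickly as $r$ grows. We therefore use it at the smallest available radius and transport it outwards. For $r_A<r\le v^{2/3}$, define
\[
\Psi=r\,(h_1(v)-\phi),\qquad j=h-h_1(v).
\]
By the definitions and \eqref{h.eq},
\begin{equation}\label{Psi.eq}
r\Theta=\Psi+rj,\qquad\rd_v\Psi=rh_1'-\lambda j,\qquad j(v,r)=\int_r^{v^{2/3}}\frac{\mu\Theta}{1-\mu}\,\frac{dr'}{r'}.
\end{equation}
In this subsection, $\Theta$, $\Psi$ and $j$ are replaced by zero for $r>v^{2/3}$. We fix $\sigma=\frac1{150}$.

\begin{prop}\label{propagation.prop}
Let $\frac15\le\beta\le\frac{17}{50}$. Assume that, for all large $V$,
\begin{equation}\label{weak}
\mathcal U_V:=\{V/2\le v\le2V,\ V^\beta\le r\le v^{2/3}\}\subset\RR\qquad\text{and}\qquad\mu\ls V^{-\sigma}\ \text{ in }\mathcal U_V.
\end{equation}
Set $N=V^{2\beta+\frac1{100}}$. Then, for large $V$ and each fixed $r\ge V^\beta$, with norms taken in $L^2([V,2V],dv)$,
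\begin{equation}\label{propagation}
\|\Psi\|+\|r\Theta\|\ls N+r^2V^{-1/2},\qquad\|j\|+\|\mu\Theta\|\ls\frac{V^{1/3}N}{r^2}+V^{-1/6}\log V.
\end{equation}
\end{prop}

\begin{proof}
Write $a=V^\beta$ and $\NN(r)=N+r^2V^{-1/2}$. By \eqref{weak}, $\int\frac{\mu}{1-\mu}\frac{dr}{r}\ls V^{-\sigma}\log V$ along any null segment in $\mathcal U_V$. By \eqref{r.eq} and \eqref{v.eq}, it follows that $\lambda\sim1$ in $\mathcal U_V$, and that $\nu$ changes by a bounded factor along outgoing segments in $\mathcal U_V$.

This has two consequences. First, an outgoing ray followed to the past from a point of $\mathcal U_V$ remains in $\{r\le v^{2/3}\}$ and reaches $r=a$ within an advanced time $C_1V^{2/3}$, unless it first crosses $v=V/2$. Second, since $|dv|=\lambda^{-1}|\nu\,du|$ on a curve of constant $r$, the map between two such curves given by outgoing rays has Jacobian comparable to $1$.

Let $\|f\|_{i,r}$ be the norm of $f(\cdot,r)$ in $L^2([V/2+iC_1V^{2/3},2V])$, and define
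\[
K_i=\sup_{r\ge a}\frac{\|r\Theta\|_{i,r}}{\NN(r)}.
\]
Lemma~\ref{morawetz.lemma} with $p=2+\frac1{25}$ gives $\|r\Theta\|_{0,r}\ls r^{2+\frac1{50}}$. Thus $\|r\Theta\|_{0,a}\ls N$ and $K_0\ls V^2$.

By \eqref{weak} and Corollary~\ref{far.cor}, $\mu\ls\bar\mu(r):=\min\{V^{-\sigma},V^{1/3}/r\}$ in $\mathcal U_V$. The last equation in \eqref{Psi.eq} and Minkowski's inequality give
\begin{equation}\label{j.est}
\|j\|_{i,r}\ls K_i\int_r^{(2V)^{2/3}}\bar\mu(r')\,\NN(r')\,\frac{dr'}{r'^2}\ls K_i\Big(\bar\mu(r)\frac Nr+V^{-1/6}\log V\Big).
\end{equation}
Since $\NN(r)\ge2rN^{1/2}V^{-1/4}\ge rV^{-1/20}$, this implies $r\|j\|_{i,r}\ls K_iV^{-\sigma}\NN(r)$.

We now integrate the equation for $\Psi$ along outgoing rays from $r=a$, using $|h_1'|\ls V^{-1}$:
\[
\|\Psi\|_{i+1,r}\ls\|\Psi\|_{i,a}+\int_a^r\big(r'V^{-1/2}+\|j\|_{i,r'}\big)\,dr'\ls\big(1+K_iV^{-\sigma}\log V\big)\NN(r).
\]
As $r\Theta=\Psi+rj$, we obtain $K_{i+1}\ls1+K_iV^{-\sigma}\log V$. Since $400\sigma>2$, it follows that $K_{400}\ls1$. For large $V$, the corresponding interval contains $[V,2V]$. The estimates \eqref{propagation} now follow from \eqref{j.est} and $\bar\mu\le V^{1/3}/r$.
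\end{proof}

\subsection{The mass bound}

We fix $b=\frac{12}{25}$ for the rest of the paper.

\begin{prop}\label{mass.prop}
We have $M\ls1$ in $\RR\cap\{r\le v^b\}$.
\end{prop}

\begin{proof}
Let $X=\Psi/r=h_1-\phi$, and consider the corrected mass $\EE=M+rX^2$. By \eqref{r.eq} and \eqref{v.eq},
\begin{align*}
\rd_r\EE&=(1-\mu)Z^2-2XZ+X^2\ \ge\ -\frac{\mu X^2}{1-\mu},\\
\rd_v\EE&=\lambda\big[(1-\mu)\Theta^2-2X\Theta+X^2\big]+2\Psi h_1'=\gamma(j-\mu\Theta)^2-\lambda\frac{\mu X^2}{1-\mu}+2\Psi h_1'.
\end{align*}
Along a curve $r=r(v)$ with $0\le\frac{dr}{dv}\le\lambda$, we therefore have
\begin{equation}\label{E.ineq}
\frac{d\EE}{dv}=\rd_v\EE-\Big(\lambda-\frac{dr}{dv}\Big)\rd_r\EE\le\gamma(j-\mu\Theta)^2+2\Psi h_1'.
\end{equation}
By Proposition~\ref{far.prop}, this applies for large $v$ to the curves $r=sv^b$ with $1\le s\le2$. Define
\[
\bar\EE(v)=\int_1^2\EE(v,sv^b)\,ds\ \ge\ M(v,v^b).
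\]
Assume \eqref{weak} for some $\beta$. We integrate \eqref{E.ineq} in $s$ and $v$ and apply Proposition~\ref{propagation.prop}. For $V\le v\le2V$, this gives
\begin{equation}\label{dyadic}
\begin{split}
\bar\EE(v)-\bar\EE(V)&\ls\sup_{V^b\le r\le4V^b}\big(\|j\|^2+\|\mu\Theta\|^2+V^{-1/2}\|\Psi\|\big)\\
&\ls V^{\frac23-4b}N^2+V^{-1/2}N+V^{-1/3}\log^2V+V^{2b-1}.
\end{split}
\end{equation}

\emph{First pass.} Take $\beta=\frac{17}{50}=\frac13+\sigma$. Then \eqref{weak} holds by Proposition~\ref{far.prop} and Corollary~\ref{far.cor}. Here $N=V^{69/100}$, and the right-hand side of \eqref{dyadic} is $O(V^{19/100})$. Summing over dyadic $V$, we obtain $M\ls v^{19/100}$ for $r\le v^b$.

\emph{Second pass.} Take $\beta=\frac15$. By the first pass, $r_A\ls v^{19/100}$, so $\mathcal U_V\subset\RR$. In $\mathcal U_V$, we have $\mu\ls V^{-1/100}$ for $r\le v^b$, and $\mu\ls V^{\frac13-b}$ for $r\ge v^b$. Thus \eqref{weak} holds again. Now $N=V^{41/100}$, and the right-hand side of \eqref{dyadic} is $O(V^{-1/25})$. This is summable over dyadic $V$, so $\bar\EE$ is bounded.
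\end{proof}

By \eqref{rA.eq} and Proposition~\ref{mass.prop}, $r_A(v)$ increases to a finite limit, which we denote by $r_+=2m_f>0$.

\section{Convergence to Schwarzschild and the accretion law}

\subsection{The red-shift estimate and the event horizon}

We write $|f|_R(v)=\sup_{r_A(v)\le r\le R}|f(v,r)|$, and set $R_0=3\sup_{r\le v^b}M$. The bounds on $Z$ below are versions of the red-shift estimates of \cite{DR05}.

\begin{lemma}\label{local.lemma}
We have $\gamma\sim1$ in $\RR$, $\lambda\sim1$ for $r\ge R_0$, and
\begin{equation}\label{mid}
\mu+\Theta^2\ls r^{-1}+v^{-1/7}\qquad\text{for }R_0\le r\le v^{2/3}.
\end{equation}
For every $R\ge R_0$, as $v\to+\infty$,
\begin{equation}\label{local}
|Z|_R+|\theta|_R+|M-r_+|_R+|\gamma-\lambda_0|_R\to0.
\end{equation}
Moreover, there is $c_R>0$ such that every solution of $\rd_vf=-\frac{\gamma\mu}{r}f+G$ satisfies, for $v\ge v_1$,
\begin{equation}\label{redshift}
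|f|_R(v)\le\exp\big(-c_R(v-v_1)\big)|f|_R(v_1)+\int_{v_1}^v\exp\big(-c_R(v-v')\big)|G|_R(v')\,dv'.
\end{equation}
\end{lemma}

\begin{proof}
For $r\ge v^b$, \eqref{mid} follows from Corollary~\ref{far.cor}, since $b-\frac13>\frac17$. For $R_0\le r\le v^b$, we have $\mu\le R_0/(3r)$, and hence $\lambda\sim\gamma\sim1$ by \eqref{r.eq}. In that range $\int Z^2dr\ls1$, so $|\theta(v,r)-\theta(v,v^b)|\ls r^{-1/2}$ by \eqref{r.eq}. This proves \eqref{mid}.

By \eqref{v.eq},
\[
\rd_v(Z^2)=-\frac2r(\gamma\mu Z^2+\theta Z)\le\frac{\theta^2}{2\gamma M}=\frac12\,\rd_v\log M.
\]
Integrating from $\{v=v_0\}$ shows that $Z$ is bounded for $r\le v^b$. The equation for $\gamma$ then gives $\gamma\sim1$ for $r\le R_0$ as well. Consequently $\gamma\mu/r\ge c_R>0$ on $\RR\cap\{r\le R\}$. Past-directed outgoing rays remain in this set, and \eqref{redshift} follows.

We apply \eqref{redshift} to $f=Z$ and $G=-\theta/r$. By Lemma~\ref{morawetz.lemma}, $|G|_R\in L^2(dv)$, so $|Z|_R\to0$ for every $R$. By \eqref{r.eq}, the oscillations of $M$, $\theta$ and $\gamma$ on $[r_A,R']$ then tend to zero for every $R'$. In particular $|M-r_+|_R\to0$. Since $\lambda(v,v^{2/3})\to\lambda_0$, \eqref{mid} and \eqref{r.eq} give
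\[
|\theta(v,R')|\ls R'^{-1/2}+o(1),\qquad|\gamma(v,R')-\lambda_0|\ls R'^{-1}+o(1).
\]
Letting $R'\to+\infty$ completes the proof of \eqref{local}.
\end{proof}

\begin{cor}\label{horizon.cor}
Part~\ref{part1} of Theorem~\ref{main.thm} holds, with $u_H=\lim_{v\to+\infty}u_A(v)$.
\end{cor}

\begin{proof}
We return to the coordinates $(u,v)$. By definition, $[u_0,u_H]\times[v_0,+\infty)\subset\RR$. For $v'\ge v$, we have $r_A(v)\le r(u_A(v'),v)\le r_A(v')$. Letting $v'\to+\infty$ gives $r_A(v)\le r(u_H,v)\le r_+$. Hence $r(u_H,v)\to r_+$, and in particular $u_H>u_0$.

Fix $u<u_H$. By \eqref{v.eq}, $|\nu|$ is increasing in $v$, so $r(u,v)-r(u_H,v)$ is bounded below by a positive constant. Since $\rd_r(r\lambda)=\gamma\sim1$, the same is true of $r\lambda(u,v)$. Thus $r(u,v)\to+\infty$. It follows that $\lambda\sim1$ along the ray for large $v$, and then that $x=r/v\gtrsim1$. By Proposition~\ref{far.prop},
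\[
v\frac{dx}{dv}=\lambda_*-x+O(v^{-1/3}).
\]
By \eqref{star2}, $\lambda_*-x>0$ for $x<1$. Since $x\le1$, we conclude that $x\to1$.
\end{proof}

\subsection{A Liouville theorem on Schwarzschild}

In this subsection only, $\gamma=\lambda_0$, $\mu=r_+/r$ and $\lambda=\gamma(1-\mu)$ denote the limiting coefficients. For $\alpha\in\mathbb R$, we consider on $\{v\le0,\ r>r_+\}$ the linear system
\begin{equation}\label{lin}
r\rd_r\theta=-\lambda Z,\qquad TZ+\rd_r(\lambda Z)=-\frac\theta r,\qquad(T+\lambda\rd_r)\Big(\frac{r\theta}{\lambda}\Big)=\frac{\gamma r}{\lambda}\Big(\alpha-\int_r^{+\infty}\frac{3\mu\theta}{r'^2}\,dr'\Big).
\end{equation}
The first two equations express the wave equation, and the third prescribes the incoming radiation.

\begin{lemma}\label{liouville.lemma}
Let $(\theta,Z)$ solve \eqref{lin} in the sense of distributions. Assume that $\theta$ is continuous with $|\theta|\ls r$, and that $Z$ is bounded on $\{r\le R\}$ for every $R$. Then
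\begin{equation}\label{profile}
\theta=\frac\alpha2\Big(r+\frac{r_+^2}{r}\Big),\qquad Z=-\frac{\alpha(r+r_+)}{2\lambda_0}.
\end{equation}
\end{lemma}

\begin{proof}
Substitution shows that \eqref{profile} solves \eqref{lin}; the last bracket in \eqref{lin} equals $\alpha(1-\frac32\mu-\frac12\mu^3)$. We may therefore assume $\alpha=0$. After a one-sided mollification in $v$, the first two equations show that the solution is smooth for $r>r_+$, and that $\theta$ is Lipschitz up to $r=r_+$.

Suppose that $|\theta|\ls r^s$ with $s\in\{0,1\}$. Integrating the third equation along outgoing rays from $r=2r_+$ gives $|r\theta|\ls1+\int_{2r_+}^rr'^{s-1}dr'$ for $r\ge2r_+$. Using this with $s=1$ and then with $s=0$, we obtain $|\theta|\ls r^{-1}\log(2+r)$.

By the first two equations, there is a function $E$ with $\rd_rE=(1-\mu)Z^2$ and $TE=(\theta^2-\lambda^2Z^2)/\gamma$. It is non-decreasing in $r$, and $(T+\lambda\rd_r)E=\theta^2/\gamma$. Let $v_1<0$ and $R\ge2r_+$. We compare $E(0,r_+)$ with the value of $E$ at the point where the outgoing ray from $(v_1,R)$ meets $\{v=0\}$. The decay of $\theta$ gives
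\[
\frac1\gamma\int_{v_1}^0\theta^2(v,r_+)\,dv=E(0,r_+)-E(v_1,r_+)\le\int_{r_+}^R(1-\mu)Z^2(v_1,r)\,dr+CR^{-1/2}.
\]
Since $\gamma$ is constant, \eqref{morawetz} holds with $E$ in place of $M$ and without the term $2\theta^2Z^2$. We integrate it with $p=3$ over $[v_1,0]\times(r_+,R]$. The boundary terms at $v=0$ and $r=R$ have a good sign, and the term at $r=r_+$ has just been estimated. Hence
\begin{equation}\label{liouville.est}
\int_{v_1}^0\int_{r_+}^R\frac{\theta^2+\lambda^2Z^2}{r^4}\,dr\,dv\ls\int_{r_+}^R(1-\mu)Z^2(v_1,r)\,dr+R^{-1/2},
\end{equation}
uniformly in $v_1$ and $R$.

For fixed $R$, the right-hand side is bounded as $v_1\to-\infty$. So $\int_{r_+}^R\lambda^2Z^2(v_1,r)\,dr\to0$ along some sequence $v_1\to-\infty$. Since $(1-\mu)Z^2\le C_R\lambda|Z|$, the integral on the right of \eqref{liouville.est} tends to zero along this sequence. Letting $R\to+\infty$ afterwards gives $\theta=Z=0$.
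\end{proof}

\subsection{Completing the proof of the accretion law}

We return to the nonlinear solution and define
\[
S(v)=\sup_{r_A(v)\le r\le v}\frac{|\theta|}{r},\qquad S_R(v)=\Big|\frac\theta r\Big|_R(v).
\]
We first show that the decay of $S$ is determined in a bounded range of $r$.

\begin{lemma}\label{localise.lemma}
For $R_0\le r\le v^{2/3}$,
\begin{equation}\label{W.mid}
|W(v,r)-W(v,v^{2/3})|\ls(r^{-1}+v^{-1/8})\,S(v).
\end{equation}
Moreover, there exist $R\ge R_0$ and $v_1$ such that, for all $v\ge v_1$,
\begin{equation}\label{localise}
\sup_{v_1\le v'\le v}v'S(v')\ls1+\sup_{v_1\le v'\le v}v'S_R(v').
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{h.eq}, $|\rd_rW|\ls S\,(\mu+\Theta^2)/r$, so \eqref{W.mid} follows from \eqref{mid}. Together with \eqref{W.far}, it gives $|W|\ls v^{-1}+(R^{-1}+v^{-1/8})S$ for $R_0\le R\le r\le v$.

Since $\lambda\sim1$ for $r\ge R_0$, there is $c_0>0$ with the following property: the past-directed outgoing ray from a point $(v,r)$ with $R\le r\le c_0v$ reaches the radius $R$ at an advanced time in $[v/2,v]$. We integrate $\rd_v(r\Theta)=rW/\lambda$ along this ray. For $r\ge c_0v$, we use instead $|\theta|\ls1$, from Proposition~\ref{far.prop}. Altogether,
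\[
S(v)\le\frac Cv+C\sup_{[v/2,v]}S_R+C\,(R^{-1}+v^{-1/8})\sup_{[v/2,v]}S,
\]
with $C$ independent of $R$. We multiply by $v$ and take the supremum. For $R$ and $v_1$ large, the last term is absorbed, up to a constant coming from $[v_1/2,v_1]$.
\end{proof}

\begin{lemma}\label{compact.lemma}
Let $v_i\to+\infty$ and $s_i>0$. Assume that $S\ls s_i$ on $[v_i/2,v_i]$, uniformly in $i$, and that $k/(v_is_i)\to\alpha\in[0,+\infty)$. Then, for every $R$,
\[
\Big|\frac{\theta}{s_i}-\frac\alpha2\Big(r+\frac{r_+^2}{r}\Big)\Big|_R(v_i)\to0.
\]
\end{lemma}

\begin{proof}
We apply \eqref{redshift} to $Z$, starting at $v_i/2$. Since $s_i\gtrsim v_i^{-1}$, this gives $|Z|_R\le C_Rs_i$ on $[3v_i/4,v_i]$. By \eqref{r.eq}, $\theta/s_i$ is therefore uniformly Lipschitz in $r$ on $[r_A,R]$ at those times.

Translate $v$ by $-v_i$. On compact subsets of $\{v\le0,\ r>r_+\}$, the coefficients $\gamma$, $\mu$, $\lambda$ converge uniformly to those of \eqref{lin}, and $\Theta\to0$, by \eqref{local}. On such sets $W/s_i$ is bounded, by \eqref{W.far}, \eqref{W.mid} and the last equation in \eqref{h.eq}. The other two equations in \eqref{h.eq} then bound both derivatives of $\Theta/s_i$. Along a subsequence, $\theta/s_i$ therefore converges locally uniformly, and $Z/s_i$ converges weakly-$*$ in $L^\infty_{\rm loc}$. The limits $(\theta_\infty,Z_\infty)$ satisfy the bounds required in Lemma~\ref{liouville.lemma}.

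The first two equations in \eqref{lin} hold for the nonlinear solution with its own coefficients, by \eqref{r.eq} and \eqref{v.eq}, and they pass to the limit. For the third, we write, for large fixed $R'$ and in the untranslated variable,
\[
W(v,r)=W(v,v^{2/3})-\int_r^{R'}\frac{\gamma\theta}{r'^2}(3\mu-\Theta^2)\,dr'+O\big((R'^{-1}+v^{-1/8})s_i\big).
\]
We divide by $s_i$, let $i\to+\infty$, and then let $R'\to+\infty$. By \eqref{W.far},
\[
\frac{W}{s_i}\to\lambda_0\Big(\alpha-\int_r^{+\infty}\frac{3r_+\theta_\infty}{r'^3}\,dr'\Big).
\]
Thus $\rd_v(r\Theta)=rW/\lambda$ yields the third equation in \eqref{lin}. By Lemma~\ref{liouville.lemma}, $\theta_\infty$ is given by \eqref{profile}, so the whole sequence converges. The Lipschitz bound in $r$ extends the convergence up to the apparent horizon.
\end{proof}

\begin{prop}\label{final.prop}
For every $R$, uniformly on $[r_A(v),R]$ as $v\to+\infty$,
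\begin{equation}\label{final}
v\theta\to\frac k2\Big(r+\frac{r_+^2}{r}\Big),\qquad vZ\to Z_1(r):=-\frac{k(r+r_+)}{2\lambda_0}.
\end{equation}
\end{prop}

\begin{proof}
Take $R$ and $v_1$ from Lemma~\ref{localise.lemma}, and suppose that $vS_R$ is unbounded. Choose $v_i\to+\infty$ with $v_iS_R(v_i)=\sup_{v_1\le v\le v_i}vS_R(v)\to+\infty$, and set $s_i=S_R(v_i)$. By \eqref{localise}, Lemma~\ref{compact.lemma} applies with $\alpha=0$. It gives $S_R(v_i)/s_i\to0$, a contradiction.

Hence $S\ls v^{-1}$ by \eqref{localise}. Lemma~\ref{compact.lemma} now applies to every sequence $v_i\to+\infty$, with $s_i=v_i^{-1}$ and $\alpha=k$. This proves the first limit.

For the second, the function $f=vZ-Z_1$ satisfies $\rd_vf=-\frac{\gamma\mu}{r}f+G$, with
\[
G=Z-\frac{\gamma\mu}{r}Z_1-\frac{v\theta}{r}-\lambda\rd_rZ_1.
\]
By \eqref{local} and the first limit, $G=\frac k2\big[\mu(1+\mu)-(1+\mu^2)+(1-\mu)\big]+o(1)=o(1)$, uniformly for bounded $r$. We conclude by \eqref{redshift}.
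\end{proof}

We can now prove part~\ref{part3} of Theorem~\ref{main.thm}. Recall that $t=2\lambda_0v$. The convergence of the metric follows from \eqref{metric} and \eqref{local}. In the coordinates $(t,r)$, we have $t\rd_t\phi=v(\theta-\lambda Z)/r$ and $t\rd_r\phi=2\lambda_0vZ/r$, so \eqref{final} gives the other two limits in \eqref{near.est}. Finally, by \eqref{rA.eq} and \eqref{final},
\[
t^2\,\frac{dm_A}{dt}=\lambda_0v^2\,\frac{dr_A}{dv}=\frac{\lambda_0}{\gamma}(v\theta)^2\Big|_{r=r_A(v)}\longrightarrow k^2r_+^2=\frac43m_f^2.
\]
This is \eqref{accretion}, and the proof of Theorem~\ref{main.thm} is complete.\qed

\end{document}
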